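# Thick embedding of complexes and manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a $k$-dimensional simplicial complex with $N$ vertices and bounded degree embeds with unit thickness in a ball of radius $O(N^{1/(n-k)})$ in $\mathbb R^n$, for every $n\ge 2k+1$. The bound is optimal. It settles the higher-dimensional Kolmogorov–Barzdin problem of Gromov and Guth, for which earlier bounds lost an unbounded factor. The embedding is found by random perturbations, one for each dyadic scale, that avoid forbidden configurations.

The same procedure removes the logarithmic factor from the quantitative Whitney embedding theorem. It also shows that a graph whose balls of radius $s$ have $O(s^k)$ vertices admits a Lipschitz injection into $\mathbb Z^{\lfloor k\rfloor+1}$, and a coarse embedding into $\mathbb Z^{2\lfloor k\rfloor+2}$.

## 1 Introduction

We determine, up to a constant factor, how large a ball is needed to hold a thick copy of every simplicial complex of a given size and bounded degree. To our knowledge, the answer was previously known only for complexes of dimension one.

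An embedding is thick if disjoint simplices stay a unit distance apart. Kolmogorov and Barzdin [KB67] proved that a graph of bounded degree with $N$ vertices embeds thickly in a ball of radius $O(\sqrt N)$ in $\mathbb R^3$, and that expanders need this much room. The analogous question for complexes is the quantitative form of general position. Bounds for it are an ingredient in estimates for the size of null-cobordisms [MW18] and in constructions of geometrically local quantum codes [Por23].

Gromov and Guth [GG12] embedded $k$-complexes of bounded degree in $\mathbb R^n$, for $n\ge 2k+1$, with radius $O(N^{1/(n-k)+\varepsilon})$. They showed that the exponent $1/(n-k)$ cannot be lowered, and left open whether it is attained. Portnoy [Por23] replaced $N^\varepsilon$ by a power of $\log N$ in the bounded-overlap form of the problem. Manin and Weinberger [MW18] proved a version for Riemannian manifolds, again with a power of a logarithm. These arguments start from a random map. At the optimal radius a unit ball meets a bounded number of simplices on average, but a random map always has some unit balls that are much more crowded.

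A related question concerns graphs whose balls of radius $s\ge2$ have at most $s^k$ vertices. Levin, and Linial, London and Rabinovich [LLR95], conjectured that these are subgraphs of the $\ell_\infty$ grid of dimension $O(k)$. Krauthgamer and Lee [KL07] showed that the correct order is $k\log k$, and that $O(k)$ dimensions suffice if edges may be stretched by a bounded factor. Bernshteyn and Yu [BY25] obtained coarse embeddings in dimension $O(k)$. Counting vertices only forces the dimension to be at least $k$.

Our approach comes from the work of Boissonnat, Dyer and Ghosh [BDG13] on Delaunay triangulations of manifolds. They express the failure of quantitative genericity through local *forbidden configurations*, and remove these by random perturbations whose success is guaranteed by a volume estimate. We run such a procedure at every dyadic scale, with an overfull cube as the forbidden configuration. The perturbations are arranged so that the losses, both in density and in Lipschitz constant, are summable over the scales.

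Section 2 recalls the perturbation method and fixes notation. Section 3 states the main results and deduces them from five lemmas. Section 4 contains the remaining proofs, including the lower bounds.

**Contributions.** Theorem 1 gives the optimal radius in the Gromov–Guth problem for all $k\ge1$ and $n\ge2k+1$. It also gives the optimal radius for maps of bounded overlap whenever $n>k$. Theorem 4 is the corresponding upper bound for Riemannian manifolds.

Theorem 2 shows that the obvious growth condition for a Lipschitz injection into $\mathbb Z^n$ is sufficient up to a power of a logarithm, and that such a power is needed. Theorem 3 determines the dimension required for coarse embeddings to within one. We do not close that last gap, nor do we find the best power of the logarithm.

## 2 The perturbation strategy

Constants $C,c>0$ may change from line to line. They depend only on the dimensions and on the parameters $L$, $D$ or $C_1$ of the statement at hand. We write $\log$ for the logarithm to base $2$, and $|\cdot|$ for the Euclidean norm of a vector or the size of a set.

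**Thickness and spread.** A finite simplicial complex $X$ has *degree at most $L$* if each vertex lies in at most $L$ simplices. A continuous map $X\to\mathbb R^n$ has *overlap at most $C$* if no closed unit ball meets the images of more than $C$ simplices. We use a strong form of thickness: an embedding is *thick* if any simplices whose images meet a common closed unit ball have a common vertex. In particular, disjoint simplices have images at distance greater than $1$.

Let $G$ be a graph with vertex set $V$ and path metric $d$. Its *growth function* is
$$\beta(s)=\max_{v\in V}|\{w: d(v,w)\le s\}|.$$
A map $F\colon V\to\mathbb R^n$ is *$\lambda$-Lipschitz* if $\|F(v)-F(w)\|_\infty\le\lambda$ for every edge $vw$. A *cube of side $r$* is any translate of $[0,r)^n$. We call $F$ *$(K,r)$-spread* if the preimage of each cube of side $r$ has at most $Kr^n$ vertices.

**Forbidden configurations.** The algorithm of [BDG13] starts from a separated point set. Separation ensures that each point can take part in only boundedly many forbidden configurations. Each of these excludes a small volume from the ball of possible perturbations, so a good perturbation exists.

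The same reasoning turns a Lipschitz, $(C,1)$-spread map into a thick embedding (Section 4.4). The difficulty is to obtain such a map. We do so by passing from scale $r$ to scale $r/2$ repeatedly. If each vertex is moved by a vector that is uniform in $[0,r]^n$, a $(K,r)$-spread map acquires expected density at most $K$ everywhere, with no loss in $K$. We construct displacements that are nearly uniform at each vertex, nearly equal at adjacent vertices, and independent at distant vertices. Overfull cubes are then unlikely enough to be avoided simultaneously.

Several ingredients have precedents. The initial random map and a final general position step appear in [GG12]. The local lemma is applied to Delaunay perturbations in [BDG15], and to graphs of polynomial growth in [KL07]. Iterating it with summable losses is an idea of Leighton, Maggs and Rao [LMR94]. Our displacements are modelled on the random shifts of Miller, Peng and Xu [MPX13].

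**Two probabilistic tools.** We use the following standard results.

*The local lemma* [EL75; AS16, Corollary 5.1.2]. Consider finitely many events, each determined by a subset of a family of independent variables. Suppose each has probability at most $p$ and shares variables with at most $\Delta$ events, itself included. If $ep\Delta\le1$, then with positive probability none occurs.

*The Hoeffding–Janson inequality* [Jan04, Theorem 2.1]. Let $Z$ be a sum of at most $M$ indicator variables that can be partitioned into at most $b$ classes, each consisting of mutually independent variables. Then, for $t>0$,
$$\Pr(Z\ge \mathbb EZ+t)\le\exp\left(-\frac{2t^2}{bM}\right).\tag{1}$$

## 3 Overview and main results

We replace the complex or manifold by a fine graph and place that graph at random, so that it is spread at a large scale. Perturbations then bring the scale down to $1$. A last perturbation produces the embedding.

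### 3.1 The setting and input data

The perturbations require only a bound on the growth of the graph.

**Hypotheses 1 (Growth up to radius $S$).** The graph $G$ is finite, and
$$\beta(s)\le \frac{Ds^n}{(\log s)^{5n+6}}\qquad\text{for }2\le s\le S.$$

A bound $\beta(s)\le Ds^k$ with $k<n$ implies this inequality on the same range, with a larger $D$. A subdivided complex has such growth only up to the size of its original simplices. For the larger scales we use a partition of unity.

**Hypotheses 2 (A $k$-dimensional graph of scale $R$).** We have integers $1\le k<n$, a number $R\ge1$, and a finite graph $G$ with the following properties.

1. **Size.** $|V|\le DR^n$, and $\beta(s)\le Ds^k$ for $1\le s\le R/D$.
2. **Partition of unity.** There are finitely many functions $\varphi_z\colon V\to[0,1]$ with sum $1$. At most $D$ of them are nonzero at any vertex. Each is nonzero on at most $DR^k$ vertices and changes by at most $D/R$ along an edge.

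### 3.2 Outline of the analysis

The parameters at the $i$th scale are
$$r=2^i,\qquad \varepsilon=i^{-2},\qquad \ell=8n\,i^5r.\tag{2}$$
In the next two lemmas, $G$ satisfies Hypotheses 1 with $S\ge i^62^i$, and $i\ge i_0$ for a sufficiently large integer $i_0=i_0(n,D)\ge16n$.

**Lemma 1 (Random displacement).** There is a random map $u\colon V\to[0,r]^n$, determined by independent labels on the vertices, such that:

1. $u$ is always $\varepsilon$-Lipschitz;
2. $u(v)$ depends only on the labels within distance $\ell$ of $v$;
3. for every vertex $v$ and Borel set $A\subset\mathbb R^n$,
$$\Pr(u(v)\in A)\le r^{-n}\Big((1+\varepsilon)^n\operatorname{vol}(A\cap[0,r]^n)+1\Big).$$

This is proved in Section 4.1. In Section 4.2 we show that some outcome has no forbidden configuration, which gives the main technical step.

**Lemma 2 (Halving the scale).** Let $F$ be $(K,r)$-spread, with $K\ge1$. Then there is an $\varepsilon$-Lipschitz map $u\colon V\to[0,r]^n$ such that $F+u$ is $\big((1+4^{n+1}\varepsilon)K,\ r/2\big)$-spread.

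Since $\sum_{i\ge2}i^{-2}<1$, the step can be repeated any number of times at a bounded total cost.

**Corollary (Spreading).** Let $I\ge1$ be an integer, and suppose Hypotheses 1 hold with $S\ge I^62^I$. If $F$ is $(K,2^I)$-spread, with $K\ge1$, then there is a $1$-Lipschitz map $u\colon V\to[0,2^{I+1})^n$ such that $F+u$ is $(CK,1)$-spread.

*Proof.* If $I<i_0$, take $u=0$. Otherwise apply Lemma 2 for $i=I,I-1,\dots,i_0$, and let $u$ be the sum of the displacements. It has the stated range and Lipschitz constant. The map $F+u$ is $(K\exp(4^{n+1}),2^{i_0-1})$-spread, and every unit cube lies in a cube of side $2^{i_0-1}$. $\square$

Applying this to a random initial placement gives the following (Section 4.3).

**Lemma 3 (Spread placement).** Under Hypotheses 2 there is a $C$-Lipschitz, $(C,1)$-spread map $F\colon V\to[0,3R)^n$.

The volume argument of [BDG13] now applies at unit scale (Section 4.4).

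**Lemma 4 (General position).** Let $Y$ be a finite $k$-complex with barycentric coordinates $\mu_v$, and let $n\ge2k+1$. Let $F$ be a $C_1$-Lipschitz, $(C_1,1)$-spread map from the vertices of its $1$-skeleton to $\mathbb R^n$. Then there is a map $f\colon Y\to\mathbb R^n$, linear on simplices, with $|f(v)-F(v)|\le1$ at each vertex and
$$|f(x)-f(y)|\ge c\max_v|\mu_v(x)-\mu_v(y)|\qquad\text{for all }x,y\in Y.\tag{3}$$

Together these give the main result.

**Theorem 1 (Thick embedding).** Let $1\le k<n$, and let $X$ be a $k$-complex with $N$ vertices and degree at most $L$. There is a constant $C=C(n,L)$ such that:

1. $X$ has a piecewise linear map of overlap at most $C$ into a ball of radius $CN^{1/(n-k)}$ in $\mathbb R^n$;
2. if $n\ge2k+1$, then $X$ has a thick piecewise linear embedding into such a ball.

For every $k$ and all sufficiently large $L$, the radius in both statements is optimal up to a constant factor.

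*Proof.* Put $R=\lceil N^{1/(n-k)}\rceil$. Order the vertices of $X$, and let $Y$ be its $R$-fold edgewise subdivision [EG00]. The vertices of $Y$ are the points of $X$ whose barycentric coordinates $\varphi_z$ all lie in $R^{-1}\mathbb Z$. Each $\varphi_z$ changes by at most $1/R$ along an edge of $Y$.

We check Hypotheses 2 for the $1$-skeleton of $Y$. A simplex of $X$ contains at most $(R+1)^k$ vertices of $Y$. Hence $|V|\le LN(2R)^k\le2^kLR^n$, and each $\varphi_z$ is nonzero on at most $2^kLR^k$ vertices. At most $k+1$ coordinates are nonzero at any point.

Given $v\in V$, choose $z$ with $\varphi_z(v)\ge1/(k+1)$. If $s<R/(k+1)$, then $\varphi_z>0$ on the ball of radius $s$ about $v$, so the ball lies in the simplices containing $z$. Each of these has at most $(2s+1)^k$ vertices whose coordinates are all within $s/R$ of those of $v$. Thus $\beta(s)\le L(2s+1)^k$, as required.

Let $F$ be given by Lemma 3 and extend it linearly over $Y$. If the image of a simplex of $X$ meets a unit ball, then that simplex contains a vertex of $Y$ mapped within distance $C$ of the ball. There are boundedly many such vertices, and each lies in at most $L$ simplices of $X$. This proves the first statement.

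For the second, take $f$ from Lemma 4. It is injective by (3). Dilate it by $3(k+1)/c$, and suppose that points $x_j$ of simplices $\sigma_j$ of $X$ have images in one closed unit ball. Choose a vertex $v$ of $Y$ with $\mu_v(x_1)\ge1/(k+1)$. By (3), $\mu_v(x_j)\ge 1/(3(k+1))>0$ for every $j$. So $v$ belongs to every $\sigma_j$, and these simplices have a common face.

Optimality is proved in Section 4.7. $\square$

### 3.3 Graphs of polynomial growth

A $1$-Lipschitz map to $\mathbb Z^n$ with fibres of size at most $C$ forces $\beta(s)\le C(2s+1)^n$. The converse nearly holds.

**Theorem 2 (Grid embedding).** Let $G$ be finite or connected, with
$$\beta(s)\le Ds^n/(\log s)^{5n+6}\qquad\text{for all }s\ge2.$$
Then there is a $1$-Lipschitz map $f\colon V\to\mathbb Z^n$ whose fibres have at most $C(n,D)$ vertices. If $G$ is finite, the image lies in a cube of side $4|V|^{1/n}$. For $n\ge2$, the exponent $5n+6$ cannot be replaced by any $a<n$, even with no restriction on the image.

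*Proof.* Suppose $G$ is finite, and let $I\ge1$ be the least integer with $2^{nI}\ge|V|$. The constant map $0$ is $(1,2^I)$-spread. Apply the Corollary and round each coordinate down. Rounding preserves the $1$-Lipschitz property.

If $G$ is infinite, exhaust it by finite connected subgraphs containing a fixed vertex. These satisfy the same growth bound. Translate their maps so that the fixed vertex goes to $0$, and take a pointwise convergent subsequence.

The last assertion is proved in Section 4.7. $\square$

To obtain an injection, choose an integer $q$ with $q^n\ge C$, multiply $f$ by $q$, and give the vertices of each fibre distinct offsets in $\{0,\dots,q-1\}^n$. Thus growth $O(s^k)$ yields a Lipschitz injection into $\mathbb Z^{\lfloor k\rfloor+1}$. Conversely, a Lipschitz injection can be scaled down and rounded to a $1$-Lipschitz map with bounded fibres. The case $a=0$ of the theorem therefore shows that this dimension is optimal for every real $k\ge2$.

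A second block of coordinates separates distant vertices (Sections 4.6 and 4.7).

**Theorem 3 (Coarse embedding).** For real $k,D\ge1$ there is a function $\rho$, with $\rho(s)\to\infty$ as $s\to\infty$, with the following property. Every connected graph with $\beta(s)\le Ds^k$ for all $s\ge1$ has a map $f\colon V\to\mathbb Z^{2\lfloor k\rfloor+2}$ satisfying
$$\rho(d(v,w))\le\|f(v)-f(w)\|_\infty\le d(v,w).$$
The statement fails in dimension $2\lfloor k\rfloor$.

### 3.4 The Riemannian setting

For a closed Riemannian manifold, a *net graph* has as its vertices a maximal $1$-separated set $P$. Two vertices are adjacent when their distance is at most $3$. The smooth counterpart of Lemma 4 is proved in Section 4.5.

**Lemma 5 (Smooth general position).** Let $M$ be a closed Riemannian $m$-manifold with $|\sec|\le10^{-4}$ and injectivity radius at least $100$, and let $n\ge2m+1$. Let $F\colon P\to\mathbb R^n$ be $C_1$-Lipschitz and $(C_1,1)$-spread on a net graph. Then there is a smooth map $f\colon M\to\mathbb R^n$ such that
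$$|df|\le C,\qquad|\nabla df|\le C,\qquad |f(x)-F(p)|\le C\ \text{ when }d_M(x,p)\le1,\tag{4}$$
and
$$|f(x)-f(y)|\ge c\min\{1,d_M(x,y)\}\qquad\text{for all }x,y\in M.\tag{5}$$

A submanifold has *reach* at least $t$ if every point at distance less than $t$ from it has a unique nearest point on it.

**Theorem 4 (Quantitative Whitney embedding).** Let $M$ be a closed Riemannian $m$-manifold with $|\sec|\le1$ and injectivity radius at least $1$, and let $n\ge2m+1$. Then $M$ has a smooth embedding $f$ into a ball of radius
$$C(n)\operatorname{vol}(M)^{1/(n-m)}$$
in $\mathbb R^n$, such that $f(M)$ has reach at least $1$ and $|f(x)-f(y)|\ge\min\{1,d_M(x,y)\}$.

*Proof.* For $z$ in a maximal $\frac14$-separated set, put $b_z=\max\{0,\frac12-d_M(z,\cdot)\}$. The sum of these functions is at least $\frac14$, and by volume comparison boundedly many are nonzero at a point. So the functions $\varphi_z=b_z/\sum_{z'}b_{z'}$ are $C$-Lipschitz.

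Put $R=\max\{100,\operatorname{vol}(M)^{1/(n-m)}\}$. Since $\operatorname{vol}(M)\ge c$, we have $R\le C\operatorname{vol}(M)^{1/(n-m)}$. Multiply all distances by $R$ and take a net graph. By volume comparison it has at most $CR^n$ vertices, its growth is at most $Cs^m$ for $1\le s\le R$, and each $\varphi_z$ is nonzero on at most $CR^m$ vertices. Thus Hypotheses 2 hold with $k=m$. Lemmas 3 and 5 give a smooth map $f$ into a ball of radius $CR$. By (5) it is an injective immersion.

By [Fed59, Theorem 4.18], the reach is at least $t$ provided that, for all $x,y$,
$$\operatorname{dist}\big(f(y)-f(x),\,df(T_xM)\big)\le|f(y)-f(x)|^2/(2t).$$
If $d_M(x,y)\le1$ in the rescaled metric, Taylor's formula along a geodesic bounds the left side by $Cd_M(x,y)^2$. Otherwise the left side is at most $|f(y)-f(x)|$. In both cases (5) gives the inequality with a constant $t>0$. A dilation of $f$ by a constant completes the proof. $\square$

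## 4 Details of the analysis

We first record a consequence of (2). Since $i\ge16n$, we have $2\ell\le i^6r\le S$. Also $\log(2\ell)\ge i$. Hypotheses 1 therefore give, for $i_0$ large,
$$b:=\beta(2\ell)\le D(16n)^n\,r^n\,i^{-6}\le r^n.\tag{6}$$

### 4.1 Random displacements

*Proof of Lemma 1.* We construct one coordinate of $u$. The others are independent copies.

Put $\tau=2ni$ and $\lambda=2r/\varepsilon$, so that $\ell=2\lambda\tau/\varepsilon$. Give each vertex $w$ an independent exponential variable $E_w$ of mean $1$, and let $T_w$ be the point of $[-\tau,\tau]$ nearest to $\ln E_w$. Define
$$h(v)=\min_w\big(\lambda T_w+\varepsilon\,d(v,w)\big),\qquad u_1(v)=\operatorname{dist}\big(h(v),2r\mathbb Z\big)\in[0,r].$$
Both functions are $\varepsilon$-Lipschitz. A term with $d(v,w)>\ell$ exceeds $\lambda\tau$, whereas the term $w=v$ is at most $\lambda\tau$. So only vertices within distance $\ell$ matter. This proves the first two properties.

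For the third, compare $h(v)$ with
$$h^\circ=\min_{d(v,w)\le\ell}\big(\lambda\ln E_w+\varepsilon\,d(v,w)\big).$$
The variable $\exp(h^\circ/\lambda)$ is a minimum of independent exponential variables, so it is exponential. Hence $h^\circ$ is distributed as $\lambda\ln E_v$ plus a constant. Its density $p$ is unimodal, with maximum $1/(e\lambda)$. For every $x$,
$$\sum_{j\in\mathbb Z}p(x+2rj)\le\frac1{2r}+\max p\le\frac{1+\varepsilon}{2r}.$$
Indeed, after a largest term is removed, each remaining term is at most the average of $p$ over the adjacent interval of length $2r$ on the side of the removed term. These intervals have disjoint interiors.

It follows that $\operatorname{dist}(h^\circ,2r\mathbb Z)$ has density at most $(1+\varepsilon)/r$ on $[0,r]$. The vector formed from $n$ independent copies has density at most $(1+\varepsilon)^nr^{-n}$. It equals $u(v)$ unless some label within distance $\ell$ of $v$ was truncated. Since $\Pr(|\ln E_w|>\tau)\le2e^{-\tau}$, inequality (6) bounds the probability of this exception by
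$$2n\,r^ne^{-2ni}=2n(4/e^2)^{ni}\,r^{-n}\le r^{-n}.\qquad\square$$

### 4.2 Avoiding overfull cubes

*Proof of Lemma 2.* Let $u$ be the random map of Lemma 1. A *test cube* is a cube of side $(1+\varepsilon)r/2$ whose lowest corner lies in $(\varepsilon r/2)\mathbb Z^n$. Every cube of side $r/2$ lies in a test cube. For a test cube $Q$, put
$$V_Q=\{v:F(v)\in Q-[0,r]^n\},\qquad Z_Q=|\{v:F(v)+u(v)\in Q\}|.$$
Only vertices of $V_Q$ can contribute to $Z_Q$, and only finitely many of the sets $V_Q$ are nonempty. The set $Q-[0,r]^n$ is a cube of side at most $2r$. Hence $|V_Q|\le2^nKr^n$, and a given vertex lies in $V_Q$ for at most $(5/\varepsilon)^n$ test cubes.

Because $F$ is $(K,r)$-spread, almost every point of $\mathbb R^n$ lies in at most $Kr^n$ of the sets $F(v)+[0,r]^n$. Integrating over $Q$ gives the volume estimate
$$\sum_v\operatorname{vol}\big(Q\cap(F(v)+[0,r]^n)\big)\le Kr^n\operatorname{vol}Q.$$
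Summing the third property of Lemma 1 over $V_Q$, we obtain
$$\mathbb EZ_Q\le(1+\varepsilon)^nK\operatorname{vol}Q+2^nK\le(1+\varepsilon)^nK\operatorname{vol}Q+\varepsilon Kr^n.$$
Call $Q$ *forbidden* if
$$Z_Q>(1+\varepsilon)^nK\operatorname{vol}Q+2\varepsilon Kr^n.$$

A greedy colouring partitions $V_Q$ into at most $b$ classes, in each of which all distances exceed $2\ell$. Within a class, the displacements depend on disjoint sets of labels, so they are independent. By (1) and (6),
$$\Pr(Q\text{ is forbidden})\le\exp\left(-\frac{2\varepsilon^2Kr^n}{2^nb}\right)\le e^{-cKi^2}.$$

The events for $Q$ and $Q'$ share labels only if $V_{Q'}$ has a vertex within distance $2\ell$ of $V_Q$. For a given $Q$, the number of such $Q'$ is at most
$$2^nKr^n\cdot b\cdot(5/\varepsilon)^n\le K(10\,i^24^i)^n.$$
The local lemma therefore applies if
$$eK(10\,i^24^i)^ne^{-cKi^2}\le1.$$
Once $ci^2\ge1$, the left side decreases in $K\ge1$. For $K=1$ it tends to $0$ as $i\to\infty$. So the condition holds for $i\ge i_0$, with $i_0$ independent of $K$.

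Fix an outcome with no forbidden cube. Each cube of side $r/2$ then receives at most
$$K(r/2)^n\big((1+\varepsilon)^{2n}+2^{n+1}\varepsilon\big)\le K(r/2)^n(1+4^{n+1}\varepsilon)$$
vertices. $\square$

### 4.3 The initial placement

*Proof of Lemma 3.* If $R$ is bounded in terms of $n$ and $D$, then so is $|V|$, and a constant map suffices. So assume that $R$ is large.

Choose independent uniform points $x_z\in[0,R)^n$, and put $F_0=\sum_z\varphi_zx_z$. This map takes values in $[0,R)^n$ and is $2D^2$-Lipschitz. At each vertex $v$, some $\varphi_z(v)$ is at least $1/D$. Conditioning on the other points shows that $F_0(v)$ has density at most $(D/R)^n$.

Let $r=2^I$ be the largest power of two not exceeding $R^{1-1/(4n)}$. The expected number of vertices mapped to a given cube of side $r$ is at most $D^{n+1}r^n$. Each vertex shares a nonzero $\varphi_z$ with at most $D^2R^k$ vertices, itself included. So $V$ splits into at most that many classes, within each of which the images are independent. By (1), the cube receives more than $(D^{n+1}+1)r^n$ vertices with probability at most
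$$\exp\left(-\frac{2r^{2n}}{D^3R^{n+k}}\right)\le\exp(-c\sqrt R),$$
where we used $k\le n-1$.

At most $(R+1)^n$ cubes of the grid $r\mathbb Z^n$ meet $[0,R)^n$. For large $R$, some outcome therefore respects the bound in all of them. Any cube of side $r$ meets at most $2^n$ grid cubes, so this $F_0$ is $(C,r)$-spread.

Finally, $I^6r\le R/D$ for large $R$, so Hypotheses 1 hold on the range needed by the Corollary. The resulting map $F=F_0+u$ is $(2D^2+1)$-Lipschitz and $(C,1)$-spread. Its values lie in $[0,R+2r)^n\subset[0,3R)^n$. $\square$

### 4.4 Avoiding flat simplices

*Proof of Lemma 4.* Put $\Lambda=2\sqrt n\,C_1+7$, and call two vertices *neighbours* if their images under $F$ are within distance $\Lambda$. Since $F$ is spread, each vertex has at most $\nu=C_1(2\Lambda+1)^n$ neighbours.

Visit the vertices in order. Choose $f(v)$ in the unit ball about $F(v)$, at distance at least $\alpha$ from the affine hull of $f(W)$ for every nonempty set $W$ of at most $n$ earlier neighbours of $v$. Each such hull lies in a hyperplane. It therefore excludes volume at most $2\alpha\omega_{n-1}$, where $\omega_j$ is the volume of the unit $j$-ball. A choice exists if we fix $\alpha\in(0,1)$ with $2^{\nu+1}\alpha\omega_{n-1}<\omega_n$. Extend $f$ linearly.

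Let $v_0,\dots,v_j$ be pairwise neighbours, listed in the order visited, with $1\le j\le n$. Consider the matrix with columns $f(v_t)-f(v_0)$. By Gram–Schmidt, the product of its singular values is at least $\alpha^j$. Each singular value is at most $\sqrt n(\Lambda+2)$, so the smallest is bounded below by a constant. Consequently
$$\Big|\sum_ta_tf(v_t)\Big|\ge c\max_t|a_t|\qquad\text{whenever }\sum_ta_t=0.\tag{7}$$

Now let $x$ and $y$ lie in simplices $\sigma$ and $\sigma'$ of $Y$. If $|f(x)-f(y)|>1$, then (3) holds for any $c\le1$. Otherwise, since the image of each simplex has diameter at most $\sqrt n\,C_1+2$, the vertices of $\sigma$ and $\sigma'$ are pairwise neighbours. There are at most $2k+2\le n+1$ of them. Apply (7) with the coefficients $\mu_v(x)-\mu_v(y)$. $\square$

### 4.5 Smooth perturbations

*Proof of Lemma 5.* Fix a smooth function $\chi$ that equals $1$ on $[0,1]$, vanishes on $[20,\infty)$, and has $\chi'<0$ on $(1,20)$. For $p\in P$ put $\psi_p=\chi(d_M(p,\cdot))$. These functions are smooth, and Hessian comparison bounds their first two derivatives. Their sum is at least $1$, and boundedly many are nonzero at any point.

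Choose independent uniform vectors $\xi_p$ in the unit ball of $\mathbb R^n$, and set
$$f=\frac{\sum_p\psi_pF(p)}{\sum_p\psi_p}+\sum_p\psi_p\xi_p.$$
Net points at bounded distance in $M$ are at bounded distance in the net graph, so their images under $F$ differ by a bounded amount. Hence (4) holds for every choice of the $\xi_p$, with a constant that we call $C_2$.

**A single pair.** We claim that for $x\ne y$ there is a $p\in P$ with
$$|\psi_p(x)-\psi_p(y)|\ge c\min\{1,d_M(x,y)\}.\tag{8}$$
If $d_M(x,y)\ge3$, take $p$ within distance $1$ of $x$. Then $\psi_p(x)=1$ and $\psi_p(y)\le\chi(2)<1$.

If $t=d_M(x,y)<3$, extend the unit-speed minimising geodesic $\gamma$ from $x$ to $y$ to length $10$, and take $p$ within distance $1$ of $\gamma(10)$. By Hessian comparison, $g(s)=d_M(p,\gamma(s))$ is convex on $[0,10]$. Since $g(0)\ge9$ and $g(10)\le1$, we get $g(t)\le g(0)-\frac45t$. Both $g(0)$ and $g(t)$ lie in $[6,11]$, where $\chi'$ is bounded away from zero. This proves (8).

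Put
$$\Phi(x,y)=\frac{f(y)-f(x)}{\min\{1,d_M(x,y)\}}.$$
Conditioning on all the vectors except the $\xi_p$ supplied by (8), we obtain
$$\Pr(|\Phi(x,y)|\le a)\le Ca^n\qquad\text{for }a>0.\tag{9}$$

**All pairs.** Let $0<\alpha<1$. Consider $p,q\in P$, possibly equal, with $|F(p)-F(q)|\le2C_2+1$. Call $(p,q)$ *forbidden* if $|\Phi(x,y)|<\alpha$ for some distinct $x\in B(p,1)$ and $y\in B(q,1)$.

We split these pairs $(x,y)$ into $O(\alpha^{-2m})$ classes, independent of the random vectors, on each of which $\Phi$ varies by $O(\alpha)$. For pairs with $d_M(x,y)\ge1$, it suffices to use $\alpha$-nets of the two balls and the bound on $df$. For the other pairs, write $y=\gamma_\theta(t)$, where $\gamma_\theta$ is the geodesic with unit initial vector $\theta$ at $x$ and $0<t<1$. Then
$$\Phi(x,y)=\int_0^1df\big(\gamma_\theta'(st)\big)\,ds.$$
In the Sasaki metric on the unit tangent bundle, $df$ is $C$-Lipschitz by (4), and the geodesic flow is $C$-Lipschitz for times up to $1$ by the curvature bound. So $\Phi$ is $C$-Lipschitz in $(\theta,t)$. Nets in the ball, in its unit tangent spheres and in the interval give $O(\alpha^{-m}\cdot\alpha^{-(m-1)}\cdot\alpha^{-1})$ classes, as required.

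Applying (9) to one pair from each class gives
$$\Pr\big((p,q)\text{ is forbidden}\big)\le C\alpha^{n-2m}\le C\alpha.$$
This event depends only on the vectors indexed within distance $21$ of $p$ or $q$. Since $F$ is spread, each net point occurs in boundedly many of the pairs $(p,q)$ under consideration. Each event therefore shares variables with a bounded number of others, independently of $\alpha$. For a small constant $\alpha$, the local lemma gives an outcome with no forbidden pair.

Given $x\ne y$, choose $p,q\in P$ with $x\in B(p,1)$ and $y\in B(q,1)$. If $|F(p)-F(q)|\le2C_2+1$, then $|\Phi(x,y)|\ge\alpha$. Otherwise $|f(x)-f(y)|\ge1$ by (4). This proves (5). $\square$

### 4.6 Separating distant vertices

*Proof of the upper bound in Theorem 3.* Put $n=\lfloor k\rfloor+1$. Distances in a subgraph are no smaller than in $G$, so the limiting argument of Theorem 2 allows us to assume that $G$ is finite. Let $f_1\colon V\to\mathbb Z^n$ be the map given by that theorem.

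We use a sequence $i_0\le i_1<i_2<\cdots$, specified below, with parameters $r_j$ and $\ell_j$ given by (2). Put $t_j=j+r_1+\dots+r_{j-1}$. Call a pair $v,w$ *$j$-critical* if
$$\|f_1(v)-f_1(w)\|_\infty\le j\qquad\text{and}\qquad d(v,w)>2\ell_j.$$
A vertex lies in at most $C(2j+1)^n$ such pairs. Choose $J$ so that there are none for $j>J$.

We select displacements $u_J,u_{J-1},\dots,u_1$ in this order, drawing $u_j$ from Lemma 1 at scale $i_j$. Write $g_j=u_j+\dots+u_J$. At step $j$, a $j$-critical pair is *forbidden* if $\|g_j(v)-g_j(w)\|_\infty\le t_j$.

The vectors $u_j(v)$ and $u_j(w)$ are independent, so this event has probability at most $((4t_j)^n+1)r_j^{-n}$. It shares labels with at most
$$2\beta(2\ell_j)\cdot C(2j+1)^n\le C(2j+1)^n(i_j^5r_j)^k$$
such events. Since $k<n$, the local lemma applies once $i_j$ is large in terms of $j$ and $t_j$. As $t_j$ involves only $i_1,\dots,i_{j-1}$, this condition defines the sequence recursively, depending only on $k$ and $D$.

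Choose each $u_j$ with no forbidden pair. The map $g_1$ is $1$-Lipschitz. The steps after step $j$ alter each coordinate of a difference by at most $t_j-j$. Hence $\|g_1(v)-g_1(w)\|_\infty>j$ for every $j$-critical pair.

Thus $f=(f_1,\lfloor g_1\rfloor)$ is $1$-Lipschitz, and $\|f(v)-f(w)\|_\infty\ge j$ whenever $d(v,w)>2\ell_j$. Take $\rho(s)=|\{j\ge1:2\ell_j<s\}|$. $\square$

### 4.7 Lower bounds

**The radius in Theorem 1.** We use the projection argument of [GG12], with complexes that were constructed later. Evra and Kaufman [EK16], using [DKW18], proved that for every $k$ there are $L$, $\mu>0$ and arbitrarily large pure $k$-complexes of degree at most $L$ with the following property. Every continuous map to $\mathbb R^k$ has a point covered by at least a fraction $\mu$ of the $k$-simplices.

Map such a complex with bounded overlap into a ball of radius $R\ge1$ in $\mathbb R^n$, and project to $\mathbb R^k$. Some $(n-k)$-dimensional slice of the ball meets the images of at least $\mu N/(k+1)$ simplices. The slice is covered by $O(R^{n-k})$ unit balls, so $R\ge cN^{1/(n-k)}$.

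This applies to any map that keeps disjoint simplices at distance at least $1$. Indeed, among the simplices whose images meet a unit ball, a maximal disjoint family has at most $3^n$ members. The overlap is therefore at most $3^n(k+1)L$.

**The logarithm in Theorem 2.** It suffices to treat $0\le a<n$, where $n\ge2$. Take cubic expanders $H$ on $q\to\infty$ vertices, so that every set $W$ of at most $q/2$ vertices has at least $h|W|$ outgoing edges, for a fixed $h>0$. Form $G$ by replacing each edge with a path of length
$$T=\left\lceil\big(q(\log q)^{a-n}\big)^{1/(n-1)}\right\rceil.$$

For $s\le T$ we have $\beta(s)=O(s)$. For $s=tT$ with $1\le t\le\log q$, we have $\beta(s)=O(T2^t)$ and $\log s=O(\log q)$. Hence
$$\frac{\beta(s)}{s^n}=O\left(T^{1-n}\frac{q}{(\log q)^n}\right)=O\big((\log s)^{-a}\big).$$
For larger $s$, use $\beta(s)=O(qT)$ and the fact that $s^n/(\log s)^a$ is increasing. Thus $\beta(s)\le Ds^n/(\log s)^a$ for all $s\ge2$, with $D$ independent of $q$.

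Suppose these graphs had $1$-Lipschitz maps to $\mathbb Z^n$ with fibres of size at most $C_0$. Partition $\mathbb Z^n$ by a uniformly translated grid of cubes of side $m=\lfloor(qT/(10C_0))^{1/n}\rfloor$. Each edge of $G$ is cut with probability at most $n/m$. So some grid cuts only
$$O\big((qT)^{1-1/n}\big)=O\big(q(\log q)^{a/n-1}\big)=o(q)$$
edges.

Delete from $H$ the edges whose paths are cut. A remaining component with $p$ vertices accounts for at least $(p-1)T$ vertices of $G$ mapped into one cube. A cube receives at most $qT/10$ vertices, so $p\le q/10+1\le q/2$. Expansion then forces at least $hq/2$ deleted edges, which is a contradiction for large $q$.

**The dimension in Theorem 3.** Let $j=\lfloor k\rfloor$, and let $X$ be the $j$-skeleton of the $(2j+2)$-simplex. By the van Kampen–Flores theorem [Mat03, Theorem 5.1.1], every continuous map $X\to\mathbb R^{2j}$ identifies two points of disjoint faces.

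As in the proof of Theorem 1, the $1$-skeleta of the $R$-fold edgewise subdivisions of $X$ have growth $O(s^j)$. Here the bound holds for all $s\ge1$, uniformly in $R$, because $X$ is fixed. Extend a $1$-Lipschitz map to $\mathbb Z^{2j}$ linearly. We obtain two vertices in disjoint faces whose images are at $\ell_\infty$ distance at most $2$. Their graph distance is at least $R/(j+1)$. Letting $R\to\infty$ excludes every function $\rho$ that tends to infinity.

## Bibliography

[AS16] N. Alon and J. Spencer. *The Probabilistic Method*, 4th edition. Wiley, 2016.

[BDG13] J.-D. Boissonnat, R. Dyer and A. Ghosh. Delaunay triangulation of manifolds. arXiv:1311.0117; *Found. Comput. Math.* 18, 2018.

[BDG15] J.-D. Boissonnat, R. Dyer and A. Ghosh. A probabilistic approach to reducing algebraic complexity of Delaunay triangulations. *ESA*, 2015.

[BY25] A. Bernshteyn and J. Yu. Large-scale geometry of Borel graphs of polynomial growth. *Adv. Math.*, 2025.

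[DKW18] D. Dotterrer, T. Kaufman and U. Wagner. On expansion and topological overlap. *Geom. Dedicata* 195, 2018.

[EG00] H. Edelsbrunner and D. Grayson. Edgewise subdivision of a simplex. *Discrete Comput. Geom.* 24, 2000.

[EK16] S. Evra and T. Kaufman. Bounded degree cosystolic expanders of every dimension. *STOC*, 2016.

[EL75] P. Erdős and L. Lovász. Problems and results on 3-chromatic hypergraphs and some related questions. In *Infinite and Finite Sets*, 1975.

[Fed59] H. Federer. Curvature measures. *Trans. Amer. Math. Soc.* 93, 1959.

[GG12] M. Gromov and L. Guth. Generalizations of the Kolmogorov–Barzdin embedding estimates. *Duke Math. J.* 161, 2012.

[Jan04] S. Janson. Large deviations for sums of partly dependent random variables. *Random Structures Algorithms* 24, 2004.

[KB67] A. N. Kolmogorov and Ya. M. Barzdin. On the realization of networks in three-dimensional space. *Problemy Kibernetiki* 19, 1967.

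[KL07] R. Krauthgamer and J. R. Lee. The intrinsic dimensionality of graphs. *Combinatorica* 27, 2007.

[LLR95] N. Linial, E. London and Y. Rabinovich. The geometry of graphs and some of its algorithmic applications. *Combinatorica* 15, 1995.

[LMR94] F. T. Leighton, B. Maggs and S. Rao. Packet routing and job-shop scheduling in O(congestion + dilation) steps. *Combinatorica* 14, 1994.

[Mat03] J. Matoušek. *Using the Borsuk–Ulam Theorem*. Springer, 2003.

[MPX13] G. Miller, R. Peng and S. C. Xu. Parallel graph decompositions using random shifts. *SPAA*, 2013.

[MW18] F. Manin and S. Weinberger. The Gromov–Guth–Whitney embedding theorem. Appendix to G. Chambers, D. Dotterrer, F. Manin and S. Weinberger, Quantitative null-cobordism. *J. Amer. Math. Soc.* 31, 2018.

[Por23] E. Portnoy. Local quantum codes from subdivided manifolds. arXiv:2303.06755, 2023.
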